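# Noncommutative Mirror Symmetry in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A punctured surface is mirror to a CY3 Jacobi algebra with a central element, and Bocklandt and van de Kreeke have matched a deformation of the two sides. We prove that neither phenomenon is special to surfaces. Every ℤ/2-graded Calabi-Yau category of odd dimension with a finite cell presentation is Morita equivalent to $\operatorname{MF}(J,\ell)$, where $J$ is the completed Jacobi algebra of a finite quiver and is CY3. In even dimension one more central variable is needed. Every formal Calabi-Yau deformation is mirror to a flat deformation of the superpotential and the central element. This applies to the wrapped Fukaya category of every Weinstein manifold.

The main step is a Darboux theorem which holds after Knörrer stabilization and needs no exactness assumption. We also treat compact objects. For the reference object $L\oplus L[1]$, the algebra of Cho, Hong and Lau is CY3, and their mirror functor is an equivalence whenever $L$ generates a smooth and proper category.

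## 1 Introduction

Noncommutative mirror symmetry seeks to describe a Fukaya category by an associative algebra $J$ and a central element $\ell$. The model case is due to Bocklandt [Bo2]. There the symplectic manifold is a punctured surface, and $J$ is the Jacobi algebra of a dimer, which is Calabi-Yau of dimension three (CY3). Bocklandt and van de Kreeke [BK] deform this equivalence in the direction that fills in the punctures, under consistency and boundedness conditions on the dimers.

Here we show that mirrors of this shape exist in all dimensions. For every Weinstein manifold $M$ of dimension $2n$ we construct a completed CY3 Jacobi algebra $J=\operatorname{Jac}(\check Q,W)$, a central element $\ell$ and a Morita equivalence

$$
\mathcal W(M)\ \simeq\ \begin{cases}\operatorname{MF}(J,\ \ell)& n\text{ odd},\\ \operatorname{MF}(J[[z]],\ \ell+z^2)& n\text{ even}.\end{cases}
$$

The right-hand side consists of all matrix factorizations. The Calabi-Yau dimension of $J$ is three however large $n$ is. Every formal Calabi-Yau deformation of the left-hand side is matched by a flat deformation $(\operatorname{Jac}(\check Q,W_q),\ell_q)$. The precise statement is Theorem 7.1, which concerns arbitrary Calabi-Yau categories with a finite cell presentation. We now explain it from several angles.

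**Mirror functors.** Cho, Hong and Lau [CHL] attach to a collection of compact Lagrangians a Jacobi algebra, a central element and a functor to matrix factorizations. They prove an injectivity statement and point out that the functor need not be an equivalence. Equivalences are known in examples, and Lau and Tan [LT] prove a local one for three-dimensional Lagrangians whose algebra is CY3. If even deformation directions are included, the construction yields a curved dg algebra instead of an ordinary algebra [CHL].

We show that it suffices to use the two reference objects $L$ and $L[1]$. The Jacobi algebra is then CY3, its cyclic deformations are flat, and the functor is fully faithful on everything that $L$ generates (Theorem 6.1). In particular, every smooth and proper Calabi-Yau category of odd dimension has a mirror of this shape.

**Adjoining the differential.** The identity of $L$ becomes an odd morphism between $L$ and $L[1]$. It therefore contributes a variable $\delta$, and commuting with $\delta$ plays the role of a differential. Adjoining such an element to a curved algebra is a device of Positselski [Po]. For path algebras with zero differential, its link with singularity categories appears in [RZ]. Ore extensions are also a known source of CY3 algebras [BP]. We combine these ideas to turn any Ginzburg-type curved algebra into an ordinary CY3 Jacobi algebra.

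**Superpotentials.** The remaining difficulty is that Calabi-Yau categories are usually not of Ginzburg type. Van den Bergh's structure theorem [VdB] concerns complete algebras and rests on exactness of the Calabi-Yau class. In general exactness fails and obstructs superpotential presentations [Da]. It is also a real restriction on wrapped Fukaya categories [Li].

We remove the obstruction by Knörrer stabilization. After tensoring with $(k[[s,t]],st)$, which does not change the category, the Calabi-Yau class has positive weight in $s$ and $t$. It is then exact by a theorem of Goodwillie. We model the stabilized algebra on a Calabi-Yau completion in the sense of Keller [Ke1], and finish with a formal change of coordinates as in [KS, VdB].

**Scope.** The mirrors are completed, depend on choices and are usually not noetherian. We do not claim that $W$ is a polynomial, and for surfaces the construction does not return the dimer algebras. If the Calabi-Yau property is not required, a finitely presented mirror of global dimension at most two suffices (Theorem 3.4). All symplectic input is quoted, and enters only in Section 7.2.

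**Structure of the paper.** Section 2 provides tools for curved algebras. Section 3 adjoins the differential, and Section 4 shows when the result is a CY3 Jacobi algebra. Section 5 proves the stable Darboux theorem. Section 6 treats the Cho-Hong-Lau construction. Section 7 assembles the main result, and the appendix contains two examples.

## 2 Preliminaries on curved algebras

In this section, we fix notation and prove a comparison lemma from which all our equivalences follow. The ground field $k$ has characteristic zero. Gradings are by ℤ/2, brackets are graded commutators, and modules are right modules. A dg functor is a *Morita equivalence* if it is quasi-fully faithful and its image split-generates.

### 2.1 Modules

**Definition 2.1.** A **curved algebra** $(A,d,h)$ is a graded algebra with an odd derivation $d$ and an even element $h$ such that $d^2=[h,-]$ and $dh=0$. The dg category $\operatorname{mod}A$ consists of finitely generated projective graded modules $M$ with an odd map $D$ satisfying

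$$D(va)=D(v)a+(-1)^{|v|}v\,da,\qquad D^2v=-vh .$$

A map satisfying only the first identity is a *connection*. Morphisms of curved algebras preserve $d$ and $h$, and induce functors by extension of scalars. For odd $c\in A$, the *change of connection*

$$(d,h)\longmapsto(d+[c,-],\ h+dc+c^2)\tag{2.1}$$

gives an isomorphic module category, by replacing $Dv$ with $Dv-(-1)^{|v|}vc$.

For an ungraded algebra $J$ with central element $\ell$ we put $\operatorname{MF}(J,\ell)=\operatorname{mod}(J,0,-\ell)$. Its objects are pairs of maps $P_1\rightleftarrows P_0$ between finitely generated projectives whose two composites equal $\ell$.

**Definition 2.2.** A **finite cell algebra** $F$ is the path algebra of a finite graded quiver with a differential that kills the vertices. We require an ordering of the arrows in which each $da$ involves only earlier arrows.

Let $R$ and $V$ be the spans of the vertices and arrows. There is an exact sequence of dg bimodules

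$$0\to F\otimes_RV\otimes_RF\to F\otimes_RF\to F\to0 .\tag{2.2}$$

The cone $P_F$ of the first map is a finite semi-free resolution of $F$.

**Lemma 2.3.** Every $C\in\operatorname{mod}F$ is a homotopy summand of a finite semi-free module. In particular, $\operatorname{mod}F$ is Morita equivalent to $F$.

*Proof.* Tensor (2.2) with $C$. The resulting sequence splits as a sequence of graded modules. Its first two terms have finite graded-split filtrations with quotients $U\otimes_RF$, where $U$ is a complex of $R$-modules. Hence $C$ is homotopically projective. It is compact because $\operatorname{Hom}_F(C,-)$ commutes with direct sums. ∎

### 2.2 Weights and deformations

A *deformation base* $(B,\mathfrak m)$ is a complete local noetherian commutative $k$-algebra with residue field $k$. The case $B=k$ is allowed throughout.

A *weighted* dg algebra is a dg algebra $A=\bigoplus_{w\ge0}A_w$ with an additional algebra grading preserved by the differential $d_0$. We filter $B\otimes A$ by

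$$\mathcal F^p=\sum_{2i+w\ge p}\mathfrak m^i\otimes A_w$$

and write $\hat A$ for the completion. The factor 2 matters only in Section 6.

**Definition 2.4.** A **lift** of $A$ is a complete filtered curved $B$-algebra $\mathcal A$ with $h\in\mathcal F^1$ and an identification of dg algebras $\operatorname{gr}\mathcal A=\operatorname{gr}B\otimes A$. A **perturbation** is a lift whose underlying algebra is $\hat A$. Differentials are always required to kill the vertices.

A *deformation* $F_q=(B\hat\otimes F,d_q,h_q)$ of a finite cell algebra is a perturbation of $F$ placed in weight zero.

**Remark 2.5.** These account for all infinitesimally curved $A_\infty$-deformations in the sense of [BK]. Indeed, the $R$-linear derivations and the elements commuting with $R$ form a dg Lie subalgebra of the Hochschild complex. As a complex it is $\operatorname{Hom}_{F^e}(P_F,F)$, so the inclusion is a quasi-isomorphism. Moreover, the Hochschild dg Lie algebra is Morita invariant [Ke2].

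### 2.3 The comparison lemma

**Lemma 2.6.** Let $\varphi:A\to A'$ be a quasi-isomorphism of weighted dg algebras. Assume that $A_0$ is a finite cell algebra, and that every object of $\operatorname{mod}A'_0$ is homotopy equivalent to one induced from $\operatorname{mod}A_0$. Then every morphism of lifts $\mathcal A\to\mathcal A'$ with associated graded $1\otimes\varphi$ induces a quasi-equivalence $\operatorname{mod}\mathcal A\to\operatorname{mod}\mathcal A'$.

*Proof.* Write $M_0$ for the reduction of a module modulo $\mathcal F^1$. The complex $\operatorname{Hom}(M,N)$ has a complete filtration with graded pieces

$$\operatorname{Hom}_{A_0}(M_0,\ N_0\otimes_{A_0}\operatorname{gr}^p\mathcal A).$$

By Lemma 2.3, replacing $\operatorname{gr}^p\mathcal A$ with $\operatorname{gr}^p\mathcal A'$ gives a quasi-isomorphic complex. Hence the functor is quasi-fully faithful.

Let $(M',D')\in\operatorname{mod}\mathcal A'$, and choose a homotopy equivalence $f_0:M_0\otimes A'_0\to M'_0$. Idempotents lift along $\mathcal A\to A_0$. We can therefore lift $M_0$ to a projective module $M$ with a connection $D$, and $f_0$ to a module map $f:M\otimes\mathcal A'\to M'$. The two errors

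$$\kappa(v)=D^2v+vh,\qquad \varepsilon=D'f-fD$$

are module maps lying in $\mathcal F^1$. They satisfy

$$[D,\kappa]=0,\qquad D'\varepsilon+\varepsilon D=-f\kappa .$$

Suppose both lie in $\mathcal F^p$. Then $(\kappa,\varepsilon)$ is a cocycle in the cone of

$$f_0\circ-:\ \operatorname{gr}^p\operatorname{End}(M)\to\operatorname{gr}^p\operatorname{Hom}(M\otimes\mathcal A',M').$$

This map is a quasi-isomorphism by the first paragraph. A primitive of the cocycle gives corrections of $D$ and $f$ in $\mathcal F^p$ which move both errors into $\mathcal F^{p+1}$. In the limit, $M\in\operatorname{mod}\mathcal A$ and $f$ is closed.

The cone of $f$ is contractible modulo $\mathcal F^1$. If $s$ lifts a contraction, then $[D,s]$ is an invertible boundary. So the cone is contractible. ∎

### 2.4 Knörrer periodicity

We need the theorem of Knörrer [Kn] with coefficients in $F_q$. Let $K$ be the module $k[[s,t]]\otimes\Lambda(\epsilon_1)$ with differential $s\,\partial/\partial\epsilon_1-t\epsilon_1$.

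**Lemma 2.7.** The functor $-\hat\otimes K:\operatorname{mod}F_q\to\operatorname{mod}(F_q[[s,t]],d_q,h_q+st)$ is a Morita equivalence.

*Proof.* The complex $\operatorname{End}(K)$ has cohomology $k$, and its differential is homogeneous in $s,t$. It therefore contracts continuously onto $k$, which proves quasi-full faithfulness.

Let $M$ be an object of the target. As a graded module it is extended from $F_q$, so $\partial_s$ and $\partial_t$ act on it. The module map $[\partial_s,D]$ has boundary $[\partial_s,D^2]=-t$. Thus $t$ is null-homotopic on $M$, and so is $s$. It follows that $M$ is a summand of $M\otimes\mathcal A'$, where

$$\mathcal A'=F_q[[s,t]]\otimes\Lambda(\epsilon_1,\epsilon_2),\qquad d\epsilon_1=s,\quad d\epsilon_2=t .$$

Changing the connection by $-t\epsilon_1$ removes $st$ from the curvature of $\mathcal A'$. Give $s,t,\epsilon_1,\epsilon_2$ weight one. Lemma 2.6 then applies to $F_q\to\mathcal A'$, so $M\otimes\mathcal A'\simeq N\otimes\mathcal A'$ for some $N\in\operatorname{mod}F_q$. After undoing the change of connection and restricting to $F_q[[s,t]]$, the latter is the cone of $t$ on $N\hat\otimes K$. ∎

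### 2.5 Calabi-Yau structures

For a perturbation $\hat A$, let $C$ be the normalized Hochschild complex over $B$. Its differential $b$ has three parts: it multiplies, applies $d$, or inserts $h$. Let $\mathsf B$ be the Connes operator. We use the complexes

$$CC^-=C[[u]],\qquad CC^{\rm per}=C((u)),\qquad CC=CC^{\rm per}/u\,CC^-$$

with differential $b+u\mathsf B$. Each is formed modulo $\mathcal F^p$ first, followed by the limit over $p$. We need three facts.

**(C1)** Extracting the term of tensor length zero from the coefficient of $u^0$ is a chain map $CC(\hat A)\to\hat A/\overline{[\hat A,\hat A]}$. This is immediate from the formulas.

**(C2)** For a weighted dg algebra, the periodicity operator is null-homotopic in each positive weight [Go; Lo, §4.1]. In positive weight, $CC^{\rm per}$ is therefore acyclic and $\mathsf B:HC\to HH$ is injective.

**(C3)** Shuffles and cyclic shuffles define a chain map $\times=\mathrm{sh}+u\,\mathrm{sh}'$ from $CC^-(A)\otimes CC^-(A')$ to $CC^-(A\otimes A')$, where the curvatures add. Without curvature this is [Lo, §4.3; GJ]. Both maps also commute with the insertion of curvature. Indeed, inserting $h$ into one (cyclic) word and then shuffling produces the same signed terms as shuffling and then inserting.

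**Definition 2.8.** A **Calabi-Yau structure** of parity $n$ on a finite cell algebra $F$ is a cycle $\eta\in CC^-(F)$ of parity $n$ whose Hochschild class

$$\eta_0\in HH(F)=H\operatorname{Hom}_{F^e}(P_F^\vee,F)$$

is a quasi-isomorphism. Here $P_F^\vee$ is the bimodule dual. A **Calabi-Yau deformation** is a deformation $F_q$ with a cycle $\eta_q\in CC^-(F_q)$ reducing to $\eta$.

## 3 The double of a curved algebra

In this section, we turn curved algebras into ordinary algebras with a central element. This already gives mirrors of global dimension two.

### 3.1 Construction

**Definition 3.1.** The **double** $A^\diamond$ of a curved algebra is generated by $A$, an odd element $\delta$ and an even element $\sigma$, subject to

$$[\delta,a]=da,\qquad \sigma a=(-1)^{|a|}a\sigma,\qquad \sigma\delta=-\delta\sigma,\qquad\sigma^2=1\qquad(a\in A).$$

Its **potential** is $\ell=\delta^2-h$.

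This is an Ore extension followed by a skew group construction. It is therefore free over $A$, on either side, with basis $\delta^j\sigma^i$.

**Lemma 3.2.**

1. The element $\ell$ is central, and $A\to(A^\diamond,[\delta,-],h)$ is a morphism of curved algebras.
2. There is an isomorphism $\operatorname{mod}(A^\diamond,[\delta,-],h)\cong\operatorname{MF}(A^\diamond,\ell)$, where on the right the grading of $A^\diamond$ is forgotten.
3. If $h=0$, then $A\to A^\diamond$ is a quasi-isomorphism.

*Proof.* The first statement follows from $[\delta^2,a]=d^2a=[h,a]$ and $[\delta,h]=dh=0$.

For the second, change the connection by $-\delta$. This gives the curved algebra $(A^\diamond,0,-\ell)$, so $D$ becomes linear with $D^2=\ell$. The map $v\mapsto(-1)^{|v|}v\sigma$ is a linear involution which anticommutes with $D$. Its eigenspaces form a matrix factorization. The construction is reversible and preserves the parity of module maps.

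For the third, we have $A^\diamond=A\otimes k^\diamond$ as complexes. The identities

$$[\delta,\delta^{2j+1}]=2\delta^{2j+2},\qquad[\delta,\delta^{2j}\sigma]=2\delta^{2j+1}\sigma$$

show that $k^\diamond$ has cohomology $k$. ∎

For a perturbation $\hat A$, we give $\delta$ and $\sigma$ weight zero and write $\hat A^\diamond$ for the completed double. It is a lift of $A^\diamond$, and the first two statements of the lemma hold for it. As a topological $B$-module it is the completion of $B\otimes A^\diamond$. It is therefore a **flat** deformation of its reduction modulo $\mathfrak m$. The leading term of $\ell$ is $\delta^2$, so $\ell$ is not a zero divisor.

### 3.2 Mirrors of dimension two

**Lemma 3.3.** Let $F$ be a finite cell algebra. Every object of $\operatorname{MF}(F^\diamond,\delta^2)$ is homotopy equivalent to one induced from $\operatorname{mod}F$.

*Proof.* Let $f:P_1\to P_0$ and $g:P_0\to P_1$ be a factorization, and put $C=\operatorname{coker}f$. This is a finitely generated module over $F^\diamond/\ell$, which is free of rank four over $F$. The map $g$ embeds $C$ into the projective $F$-module $P_1/\ell P_1$. Path algebras are hereditary, so $C$ is finitely generated projective over $F$.

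Grade $C$ by the action of $\sigma$ and put $D_Cc=-c\sigma\delta$. The defining relations give the Leibniz rule and $D_C^2=0$. So $C\in\operatorname{mod}F$.

The factorization induced from $C$ has even part $C\otimes_{F[\sigma]}F^\diamond$. Its differential sends $c\otimes1$ to $c\sigma\otimes\delta-c\sigma\delta\otimes1$. Its cokernel is therefore $C$ again.

Finally, factorizations with isomorphic cokernels are homotopy equivalent, by Eisenbud's argument [Ei]. Their maps $f$ are projective resolutions of the same module, and hence homotopy equivalent. The comparison maps and homotopies are compatible with $g$ because $\ell$ is not a zero divisor. ∎

**Theorem 3.4.** Let $F$ be a finite cell algebra. Then $F^\diamond$ is a finitely presented algebra of global dimension at most two. For every deformation $F_q$, including $F$ itself, there is a quasi-equivalence

$$\operatorname{mod}F_q\longrightarrow\operatorname{MF}(F_q^\diamond,\ \delta^2-h_q).$$

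*Proof.* An Ore extension raises the global dimension by at most one, and a skew group construction with ℤ/2 preserves it. The equivalence follows from Lemmas 2.6, 3.2 and 3.3. ∎

## 4 Jacobi algebras from Darboux models

In this section, we show that the double of a preprojective algebra with a Hamiltonian differential is a CY3 Jacobi algebra.

### 4.1 Jacobi algebras

Let $\check Q$ be a finite quiver whose arrows have non-negative weights, and complete $B\check Q$ as in Section 2.2. Following [BK], a *superpotential* is a convergent sum of cycles which is invariant under rotation. We allow cycles of any positive length. Writing $W=\sum_aa\,\partial_aW$ defines the derivatives. The algebra $J=\operatorname{Jac}(\check Q,W)$ is the quotient by the closed ideal that they generate.

There is a self-dual complex of bimodules [Gi, Bo1]

$$0\to J\otimes J\to J\otimes B\check Q_1^*\otimes J\to J\otimes B\check Q_1\otimes J\to J\otimes J\to0\tag{4.1}$$

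with completed tensor products over $B\check Q_0$. The outer maps are commutators with the arrows, and the middle map is the Hessian of $W$. We call $J$ **CY3** if (4.1) is a resolution of $J$. Self-duality then gives $\operatorname{RHom}(J,J\hat\otimes J)\cong J[-3]$ for complete bimodules.

### 4.2 Darboux models

**Definition 4.1.** A **Darboux model** of weight $m\ge1$ is a weighted dg path algebra $\Gamma$ of a finite quiver, with the following arrows:

- pairs $x_j,\xi_j$ of opposite arrows, with $x_j$ even, $\xi_j$ odd and weights adding up to $m$;
- an even loop $\tau_i$ of weight $m$ at every vertex.

With $\tau=\sum\tau_i$, we require

$$d_0\tau=\pi:=\sum_j[x_j,\xi_j].$$

We also require that $d_0x_j$ and $d_0\xi_j$ do not involve $\tau$, that $\Gamma_0$ is a finite cell algebra, and that every vertex carries a pair of loops $x_{(i)},\xi_{(i)}$. A perturbation $(d,h)$ is **Darboux** if $d\tau=\pi$.

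Put $\Pi=\Gamma/(\tau,\pi)$. The next lemma is Anick's inertness argument [An].

**Lemma 4.2.** The projection $\Gamma\to\Pi$ is a quasi-isomorphism. The paths in the $x_j,\xi_j$ which contain no word $x_{(i)}\xi_{(i)}$ form a basis of $\Pi$.

*Proof.* Order paths by length and then lexicographically, with the $x_{(i)}$ as the largest arrows. The component of $\pi$ at the vertex $i$ has leading term $x_{(i)}\xi_{(i)}$.

First keep only the part $\tau\mapsto\pi$ of the differential. Filter $\Gamma$ by the path obtained on substituting $x_{(i)}\xi_{(i)}$ for each $\tau_i$. Occurrences of these words cannot overlap. The graded piece belonging to a path with $j$ occurrences is therefore the $j$-th tensor power of an acyclic two-term complex. Hence the cohomology is $\Pi$, with the stated basis.

The rest of $d_0$ preserves the number of letters $\tau$. This number is bounded in each weight, so the conclusion holds for $d_0$ as well. ∎

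For a Darboux perturbation we have $d\pi=d^2\tau=[h,\tau]$. The curved structure therefore descends to $\hat\Pi$.

### 4.3 The CY3 property

**Theorem 4.3.** Let $\hat\Gamma$ be a Darboux perturbation of a Darboux model, and put $J=\hat\Pi^\diamond$. Then:

1. $J$ is the Jacobi algebra of a finite quiver with superpotential.
2. $J$ is CY3.
3. The functor $\operatorname{mod}\hat\Gamma\to\operatorname{MF}(J,\ell)$ is a quasi-equivalence.

*Proof.* We first construct the superpotential. The idempotents $p_\pm=(1\pm\sigma)/2$ split every vertex in two. They split every $a\in\{x_j,\xi_j,\delta_i\}$ into two arrows $a^\pm=ap_\pm$, where $\delta_i$ is the component of $\delta$ at $i$. This defines the quiver $\check Q$. Let $\bar d$ be the derivation obtained from $d$ by setting $\tau=0$. Then $J$ is the quotient of the completed path algebra by the relations

$$\pi,\qquad r_a=[\delta,a]-\bar da\quad(a=x_j,\xi_j).$$

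Setting $\tau=0$ in $d\pi=[h,\tau]$ gives $\bar d\pi=0$ in the path algebra. Applying the derivation $[\delta,-]-\bar d$ to $\pi$ therefore gives

$$\sum_j\big(r_{x_j}\xi_j+x_jr_{\xi_j}-r_{\xi_j}x_j+\xi_jr_{x_j}\big)=\delta\pi+\pi\delta.\tag{4.2}$$

Put $\rho_{x_j}=\sigma r_{\xi_j}$, $\rho_{\xi_j}=-\sigma r_{x_j}$ and $\rho_\delta=\sigma\pi$. Multiplying (4.2) by $\sigma$ turns it into $\sum_aa\rho_a=\sum_a\rho_aa$. This says that

$$W=\sum_aa\rho_a=\sigma\Big(\sum_j(x_jr_{\xi_j}+\xi_jr_{x_j})-\delta\pi\Big)\tag{4.3}$$

is invariant under rotation. Its derivatives are $\partial_{a^\pm}W=p_\pm\rho_a$, and these generate the ideal of relations.

Next we prove that (4.1) is a resolution. Give its generators the weights $m$, $m-\operatorname{wt}a$, $\operatorname{wt}a$ and $0$. Since $J$ is a lift of $\Pi^\diamond$, the associated graded complex is $\operatorname{gr}B$ tensored with the complex (4.1) for $\Pi^\diamond$. By completeness it suffices to treat the latter.

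Filter that complex by the number of letters $\delta$. This filtration is increasing, exhaustive and bounded below. Passing to the associated graded sets $\bar d=0$. Denote the resulting cubic superpotential by $W_\delta$.

Take the $\delta_i^\pm$ as the largest arrows. The leading terms of the quadratic relations are then the lifts of

$$\delta x_j,\qquad\delta\xi_j,\qquad x_{(i)}\xi_{(i)} .$$

By Lemma 4.2, the paths avoiding these form a basis of $\operatorname{Jac}(\check Q,W_\delta)$. This algebra is therefore Koszul [Pr]. The generators in degree $N$ of its Koszul complex are counted by the paths of length $N$ all of whose subpaths of length two are leading terms. For $N=3$ these are the lifts of $\delta x_{(i)}\xi_{(i)}$, one at each vertex. For $N\ge4$ there are none. The components of $W_\delta$ at the vertices are nonzero and thus span the third term. So (4.1) is the Koszul bimodule resolution.

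Finally, $\Gamma\to\Pi\to\Pi^\diamond$ is a quasi-isomorphism by Lemmas 4.2 and 3.2. In weight zero it is the inclusion $\Gamma_0\to\Gamma_0^\diamond$. The third statement follows from Lemmas 3.3 and 2.6. ∎

## 5 A stable Darboux theorem

In this section, we bring an arbitrary Calabi-Yau algebra into Darboux form. Fix a finite cell algebra $F$ with a Calabi-Yau structure $\eta$ of parity $n$. We use even central variables of weight one, as follows:

| | $m$ | $S$ | $f$ | $A'$ |
|---|---|---|---|---|
| $n$ odd | $2$ | $k[s,t]$ | $st$ | $F[s]$ |
| $n$ even | $1$ | $k[t]$ | $t^2$ | $F$ |

Put $A=F\otimes S=A'[t]$. A deformation $F_q$ gives the perturbation $\hat A_q=(\hat A,d_q,h_q+f)$.

**Theorem 5.1.** There are a Darboux model $\Gamma$ of weight $m$ and a quasi-isomorphism $\varphi:\Gamma\to A$, which has a section in weight zero, with the following property. For every Calabi-Yau deformation $F_q$ there is a Darboux perturbation $\hat\Gamma_q$ which, after a change of connection, admits a morphism to $\hat A_q$ with associated graded $1\otimes\varphi$. The reduction of $\hat\Gamma_q$ modulo $\mathfrak m$ can be chosen independently of the deformation.

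We construct $\Gamma$, transfer the perturbation to it, extend $\tau$ to a cyclic cocycle, and then change coordinates.

### 5.1 The graded model

We first choose a surjective quasi-isomorphism $G\to A'$ from a finite cell algebra whose arrows have weight at most $m-1$. For $m=1$ start with $F$. For $m=2$ start with the tensor algebra $T_F(P_F)\to T_F(F)=F[s]$, with $P_F$ in weight one. In both cases, adjoin at every vertex an odd loop $\alpha_i$ and an even loop $\beta_i$ of weight $m-1$. Put $d\beta_i=\alpha_i$ and map both to zero.

Let $\Theta=P_G^\vee$, and let $\Gamma=T_G(\Theta)$ be the Calabi-Yau completion [Ke1]. The bimodule $\Theta$ is free on even loops $\tau_i$ and on arrows $a^*$, one for each arrow $a$ of $G$. The arrow $a^*$ is opposite to $a$ in direction and in parity. We give $a^*$ weight $m-\operatorname{wt}a\ge1$ and $\tau_i$ weight $m$.

Dualizing (2.2) shows that $d_0a^*$ does not involve $\tau$ and that $d_0\tau=\sum\pm[a,a^*]$. The signs can be absorbed into the $a^*$. Thus $\Gamma$ is a Darboux model with $\Gamma_0=G_0$, and $G_0\to F$ has a section. It is also a finite cell algebra: list the arrows of $G$, then their duals in reverse order, then the $\tau_i$.

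Put $\gamma=\eta_0\times ds$ if $m=2$, and $\gamma=\eta_0$ if $m=1$. This is an even nondegenerate class of weight $m-1$ in

$$HH(A')=H\operatorname{Hom}_{G^e}(\Theta,A').$$

Represent it by a quasi-isomorphism $\psi:\Theta\to A'$ which lowers the weight by one. The values on the $\alpha_i^*$ and $\beta_i^*$ form an acyclic direct summand of this Hom complex, with $d_0\alpha_i^*=\pm\beta_i^*$. We may therefore assume that $\psi(\alpha_i^*)$ is the vertex $i$ and that $\psi(\beta_i^*)=0$.

Extend $G\to A'$ to $\varphi:\Gamma\to A'[t]$ by $\theta\mapsto\psi(\theta)t$. This is a quasi-isomorphism on every tensor power of $\Theta$. It is surjective because $t$ lies in its image.

### 5.2 Transfer of the perturbation

**Lemma 5.2.** There is a perturbation $(d,h)$ of $\Gamma$ for which $\varphi:\hat\Gamma\to\hat A_q$ is a morphism of curved algebras.

*Proof.* The ideal $I=\ker\varphi$ is acyclic. So is the complex of $R$-linear derivations $\Gamma\to I$, as one sees by filtering by the arrows of $\Gamma$.

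By surjectivity, we can choose a derivation $d$ lifting $d_q$ such that $d-d_0$ raises the filtration. We also choose $h\in\mathcal F^1$ lifting $h_q+f$ and commuting with the vertices. The errors $e=d^2-[h,-]$ and $dh$ take values in $\hat I$ and satisfy

$$d(dh)=e(h),\qquad[d,e]=-[dh,-].$$

Suppose that $dh\in\mathcal F^p$ and that $e$ raises the filtration by $p$. This holds for $p=1$. By the first identity, $dh$ is closed in $\operatorname{gr}^p\hat I$. Subtracting a primitive from $h$ gives $dh\in\mathcal F^{p+1}$ and keeps the condition on $e$.

By the second identity, the leading term of $e$ is now a closed derivation, and hence equals $[d_0,\theta]$ for some $\theta$. Subtracting a lift of $\theta$ from $d$ makes $e$ raise the filtration by $p+1$, and changes $dh$ only within $\mathcal F^{p+1}$. The process converges. ∎

### 5.3 Exactness after stabilization

This is the step that uses the full class $\eta_q$.

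**Lemma 5.3.** There is an even element $\hat\tau\in\tau+\mathcal F^{m+1}$ such that $d\hat\tau\in\overline{[\hat\Gamma,\hat\Gamma]}$.

*Proof.* Consider the curved algebra $(\hat S,0,f)$. The Hochschild-Kostant-Rosenberg map takes $b$ to $\pm\,df\wedge-$ and $\mathsf B$ to the de Rham differential. It is a quasi-isomorphism on the associated graded. The volume form $\omega$ of $S$ has weight $m$ and is killed by both operators. Hence there is a cycle $\nu\in CC^-(\hat S)$ of weight at least $m$ with leading class $\omega$.

By (C3), $\eta_q\times\nu$ is a cycle in $CC^-(\hat A_q)$ of weight at least $m$. The differential of $\hat A_q$ does not lower the weight. So the part of $CC^{\rm per}(\hat A_q)$ of weight at least $m$ is a subcomplex, and it is acyclic by (C2) and completeness. A primitive of $u(\eta_q\times\nu)$ therefore gives a cycle $\zeta\in\mathcal F^mCC(\hat A_q)$. Its leading class $\zeta_0\in HC(A)_m$ satisfies

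$$\mathsf B\zeta_0=\eta_0\times\omega\quad\text{in }HH(A).$$

We now identify $\zeta_0$. The part of the Connes complex of $\Gamma$ that is linear in $\Theta$ is the Hochschild complex of $G$ with coefficients in $\Theta$. Its homology is $H\operatorname{End}_{G^e}(\Theta)$. Let $\iota\in HC(\Gamma)_m$ be the class of the identity. Its image in the homology of $\Gamma/[\Gamma,\Gamma]$ is the class of $\tau$.

By the definition of $\varphi$ we have $\varphi_*\iota=\gamma\times t$. Since $\eta_0$ lifts to $CC^-$, we have $\mathsf B\gamma=0$. Hence

$$\mathsf B\varphi_*\iota=\pm\gamma\times dt=\pm\eta_0\times\omega .$$

After changing the sign of $\nu$ if necessary, the injectivity in (C2) gives $\zeta_0=\varphi_*\iota$.

The map $\mathcal F^mCC(\hat\Gamma)\to\mathcal F^mCC(\hat A_q)$ is a surjective quasi-isomorphism, because this holds on the associated graded. Lift $\zeta$ to a cycle and apply (C1). We obtain $\hat\tau\in\mathcal F^m$ whose differential is a sum of commutators. Its leading term differs from $\tau$ by commutators and a boundary $d_0g$. Subtract those commutators and $d\tilde g$, where $\tilde g$ lifts $g$. This is allowed because $d^2\tilde g=[h,\tilde g]$. ∎

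### 5.4 Darboux coordinates

**Lemma 5.4.** After a change of connection and an automorphism of $\hat\Gamma$ which is the identity on the associated graded, we have $d\tau=\pi$.

*Proof.* Discard the non-closed paths from $\hat\tau$, since these are commutators. Then use the components of $\hat\tau$ as new generators $\tau_i$. Now $d\tau=\pi+r$, where $r\in\mathcal F^p$ for some $p>m$, and $r$ is a sum of commutators supported on closed paths.

Every such commutator is a sum of commutators with single arrows. We can therefore write

$$r=\sum_j\big([x_j,y_j]+[\xi_j,z_j]\big)+[\tau,c].$$

Here $y_j$ has the direction and parity of $\xi_j$, and $z_j$ has those of $x_j$. Their filtration degrees exceed the weights of $\xi_j$ and $x_j$ by at least $p-m$. The element $c\in\mathcal F^{p-m}$ is odd and commutes with the vertices.

Changing the connection by $c$ removes the last term. In the coordinates $x_j'=x_j-z_j$ and $\xi_j'=\xi_j+y_j$ we then have

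$$d\tau=\sum_j[x_j',\xi_j']+\sum_j[z_j,y_j].$$

The new error is a sum of commutators in $\mathcal F^{2p-m}\subset\mathcal F^{p+1}$. Iterating gives convergent changes of coordinates and of connection. ∎

*Proof of Theorem 5.1.* Only the last assertion remains. Run the construction for $B=k$ first. For general $B$, start the iterations of Lemmas 5.2 and 5.4 from lifts of the solutions found for $B=k$. All errors then vanish modulo $\mathfrak m$, and the corrections can be chosen to vanish as well.

The choices in Lemma 5.3 are lifts along surjections, or primitives in complexes whose associated graded is $\operatorname{gr}B$ tensored with an acyclic complex. Reduction of such a complex modulo $\mathfrak m$ is surjective with acyclic kernel. So these choices lift too. ∎

## 6 A doubled Cho-Hong-Lau construction

In this section, we show that for compact objects the double arises directly from Floer theory.

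We recall the construction from [CHL] and [BK, Section 7]. Let $\mathbb L$ be a finite collection of objects whose products are cyclic for an odd pairing. Choose a basis $X_e$ of the odd morphisms complementary to the co-identities, with dual basis $Y_e$. Introduce an arrow $x_e$ for each $X_e$, put $\mathbf b=\sum x_eX_e$ and expand

$$\sum_j\mu^j(\mathbf b,\dots,\mathbf b)=\ell\cdot\mathrm{id}+\sum_eR_eY_e .$$

The algebra $J_{\mathbb L}$ is the path algebra, completed in all arrows, modulo the closed ideal generated by the $R_e$. The mirror functor sends $X$ to $J_{\mathbb L}\otimes\operatorname{Hom}(\mathbb L,X)$ with differential $\sum\mu(-,\mathbf b,\dots,\mathbf b)$. We place signs by the Koszul rule and reverse paths where needed to obtain right modules.

**Theorem 6.1.** Let $\mathcal C$ be a strictly unital $A_\infty$-category with finite-dimensional hom spaces. Let $L$ be an object such that $E=\operatorname{End}(L)$ is minimal, is cyclic for an odd nondegenerate pairing, and has dimension at least four. Put $\mathbb L=\{L,L[1]\}$. Then:

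1. $J_{\mathbb L}$ is a CY3 Jacobi algebra.
2. The mirror functor is $\operatorname{Hom}(L,-)$ followed by a quasi-equivalence from finite-dimensional $E$-modules to $\operatorname{MF}(J_{\mathbb L},\ell)$.
3. It is quasi-fully faithful on the objects split-generated by $L$. If $\mathcal C$ is smooth and $L$ split-generates, it is a Morita equivalence.
4. Every strictly unital deformation of $E$ which is cyclic for the same pairing gives a flat CY3 deformation of $J_{\mathbb L}$.

The condition on the dimension can always be met by replacing a nonzero $L$ with $L\oplus L$.

*Proof.* We first extract a Darboux perturbation from $E$, or from its deformation. Choose a basis $1,X_j,Y_j,1^*$ of $E$, with $X_j$ odd and dual to $Y_j$, and with $1^*$ dual to $1$. Consider the universal odd element

$$\mathbf b=\delta\cdot1+\sum_jx_jX_j+\sum_j\xi_jY_j+\tau\cdot1^* .$$

The $A_\infty$-relations say that the derivation $\mathsf Q$ defined by $\mathsf Q\mathbf b=-\sum\mu(\mathbf b,\dots,\mathbf b)$ squares to zero. By strict unitality,

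$$\mathsf Q\delta=h-\delta^2,\qquad\mathsf Qa=da-[\delta,a]\quad(a=x_j,\xi_j,\tau),$$

where $h$ and $da$ do not involve $\delta$. Then $(d,h)$ is a curved structure on the power series algebra $\hat\Gamma$ in $x_j,\xi_j,\tau$. It is the dual of the curved bar construction of $E$. For $B=k$, unwinding the definitions identifies $\operatorname{mod}\hat\Gamma$ with the dg category of finite-dimensional strictly unital $E$-modules [Po].

The series $d\tau$ records the values $\langle\mu(\dots),1\rangle$. By cyclicity and unitality only $\mu^2$ contributes, and $d\tau=\sum[x_j,\xi_j]$ after fixing the sign of $\tau$. Give $x_j,\xi_j$ weight one and $\tau$ weight two. Since $E$ is minimal and $\mathfrak m\subset\mathcal F^2$, the series $dx_j$, $d\xi_j$ and $h$ lie in $\mathcal F^2$. So we have a Darboux perturbation of the model with $\Gamma_0=k$ and $d_0x_j=d_0\xi_j=0$.

Next we identify $J_{\mathbb L}$. We have $\operatorname{End}(L\oplus L[1])=E\otimes\operatorname{End}(k^{1|1})$. Apart from the two co-identities, its odd part is spanned by the diagonal copies of $X_j$ and the off-diagonal copies of $Y_j$ and $1$. The quiver of $\mathbb L$ is therefore $\check Q$. Its element $\mathbf b$ is obtained from ours by $\tau\mapsto0$ and $a\mapsto a^++a^-$. Hence

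$$\sum\mu(\mathbf b,\dots,\mathbf b)=(\delta^2-h|_{\tau=0})\cdot1+\sum_jr_{x_j}X_j+\sum_jr_{\xi_j}Y_j-\pi\cdot1^* .$$

These are the potential and the relations of Section 4. Thus $J_{\mathbb L}$ is $\hat\Pi^\diamond$, completed further in $\delta$. The same substitution identifies the mirror functor with $\operatorname{Hom}(L,-)$ followed by extension of scalars along $\hat\Gamma\to J_{\mathbb L}$. The insertion of $\delta\cdot1$ corresponds to the change of connection in Lemma 3.2.

It remains to check that Theorem 4.3 survives the extra completion. The differential raises the filtration of $\hat\Pi$ by one. We may therefore give $\delta$ weight $\frac12$, and completing for this filtration gives

$$J_{\mathbb L}=\prod_{j\ge0}\big(\hat\Pi\,\delta^j\oplus\hat\Pi\,\delta^j\sigma\big).$$

This proves flatness. The associated graded is $\operatorname{gr}B\otimes\operatorname{Jac}(\check Q,W_\delta)$, so (4.1) is a resolution as before.

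For the original filtration, $J_{\mathbb L}$ is a lift of $\Pi^\diamond$ with $k[\delta]$ replaced by $k[[\delta]]$. The proofs of Lemma 3.2 and of Lemma 3.3 for $F=k$ are unaffected by this replacement. Lemma 2.6 now gives the second statement.

The third statement follows from the Yoneda lemma and the fact that finite-dimensional modules over a smooth algebra are perfect. ∎

## 7 Mirror symmetry

In this section, we combine the preceding results and apply them to Fukaya categories.

### 7.1 Main result

**Theorem 7.1.** Let $F$ be a finite cell algebra with a Calabi-Yau structure of parity $n$. There are a finite weighted quiver $\check Q$, a superpotential $W$ and a central non-zero-divisor $\ell\in J=\operatorname{Jac}(\check Q,W)$ such that:

1. $J$ is CY3.
2. $F$ is Morita equivalent to $\operatorname{MF}(J,\ell)$ if $n$ is odd, and to $\operatorname{MF}(J[[z]],\ell+z^2)$ if $n$ is even.
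3. Every Calabi-Yau deformation $F_q$ gives a deformation $W_q$ of $W$. The algebra $J_q=\operatorname{Jac}(\check Q,W_q)$ is a flat CY3 deformation of $J$, and $\ell$ lifts to a central element $\ell_q$.
4. The equivalence in (2) lifts to a Morita equivalence between $\operatorname{mod}F_q$ and $\operatorname{MF}(J_q,\ell_q)$, respectively $\operatorname{MF}(J_q[[z]],\ell_q+z^2)$.

*Proof.* Take $\hat\Gamma_q$ from Theorem 5.1 and put $J_q=\hat\Pi_q^\diamond$. Define $W_q$ by (4.3) and $\ell_q=\delta^2-h$. The case $B=k$ defines $J$, $W$ and $\ell$. Statements (1) and (3) follow from Theorem 4.3 and the flatness of completed doubles.

Let $n$ be odd. We have functors

$$\operatorname{mod}F_q\xrightarrow{\ \hat\otimes K\ }\operatorname{mod}\hat A_q\longleftarrow\operatorname{mod}\hat\Gamma_q\longrightarrow\operatorname{MF}(J_q,\ell_q).\tag{7.1}$$

The first is a Morita equivalence by Lemma 2.7. The second is a quasi-equivalence by Lemma 2.6, whose hypothesis in weight zero holds because $\varphi$ has a section there. The third is a quasi-equivalence by Theorem 4.3.

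Let $n$ be even. Adjoin a central variable $z$ of weight one to $\hat A_q$, $\hat\Gamma_q$ and $J_q$, and subtract $z^2$ from their curvatures. This changes $\ell_q$ to $\ell_q+z^2$. The parts of weight zero are unchanged, so Lemma 2.6 still applies to the last two functors. Lemma 2.7 applies to the first, since $t^2-z^2=(t-z)(t+z)$.

This proves (4). The case $B=k$, together with Lemma 2.3, gives (2). ∎

**Remark 7.2.** The deformed categories of [BK] also contain objects whose defining equation holds only modulo $\mathfrak m$, with the failure serving as curvature. The functors in (7.1) extend to these objects by the same formulas. Their leading terms are the Morita equivalences for $B=k$. So the deformed category of matrix factorizations of $(J_q,\ell_q)$ corresponds to $F_q$ in this sense as well.

### 7.2 Fukaya categories

**Corollary 7.3.** Let $M$ be a Weinstein manifold of finite type and dimension $2n$. Theorem 7.1 applies to its ℤ/2-graded wrapped Fukaya category over $k$, with parity $n$. Theorem 3.4 applies to all its formal deformations, whether Calabi-Yau or not.

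*Proof.* By Giroux and Pardon [GP], $M$ is deformation equivalent to the total space of a Lefschetz fibration with Weinstein fibre. By Ganatra, Pardon and Shende [GPS], the thimbles form a full exceptional collection in the Fukaya-Seidel category, and $\mathcal W(M)$ is its quotient by finitely many linking disks.

A directed category with finite-dimensional hom spaces has a finite cell model, namely the cobar construction of its bar construction. Killing a twisted complex amounts to adjoining the finitely many entries of a contracting homotopy. These can be ordered as in Definition 2.2 because the twisted differential is strictly triangular. So $\mathcal W(M)$ is Morita equivalent to a finite cell algebra.

The open-closed map of a Weinstein manifold hits the unit [CDGG, GPS]. Under this condition, [Ga, Theorem 3] provides a Calabi-Yau structure in the sense of Definition 2.8. ∎

**Corollary 7.4.** Every smooth and proper ℤ/2-graded Calabi-Yau category of odd dimension is Morita equivalent, through a Cho-Hong-Lau functor, to $\operatorname{MF}(J,\ell)$ for a complete CY3 Jacobi algebra $J$ on two vertices.

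*Proof.* We may assume that the category is nonzero. Choose a split-generator $L$ whose endomorphism cohomology has dimension at least four. Its endomorphism algebra has a minimal model which is strictly unital and cyclic [KS, AT]. Apply Theorem 6.1. ∎

This includes the derived category of every smooth projective variety of odd dimension with trivial canonical bundle, with its grading reduced modulo two. It also includes the Fukaya category of a closed symplectic manifold of dimension $4j+2$, whenever that category is defined, smooth and Calabi-Yau. In the monotone and aspherical settings of [Ga], these conditions hold if the open-closed map hits the unit [Ga, Theorems 2 and 3].

## A Examples

### A.1 The smallest case

Let $E=H^*(S^1\times S^2)$. There is one pair $x,\xi$, with $dx=d\xi=h=0$. The elements $x$, $\xi$ and $\delta\sigma$ commute. So $J_{\mathbb L}$ is the completed skew group algebra of $\mathbb A^1\times\mathbb A^2/\{\pm1\}$, which is a dimer algebra, and $\ell=\delta^2$.

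Now deform by $d\xi=g(x)$, where $g$ has coefficients in $\mathfrak m$. This perturbation is Darboux because $[x,g(x)]=0$. The superpotential acquires the term $-\sigma xg(x)$, and one relation becomes $\delta\xi+\xi\delta=g(x)$. The elements $x$, $\ell=\delta^2$, $v=\xi^2$ and $w=\sigma(\delta\xi-\xi\delta)$ are central and satisfy

$$w^2+4\ell v=g(x)^2 .$$

Thus the algebra deforms while the potential stays central.

### A.2 Hypersurface singularities

Let $f\in\mathbb C[[z_1,\dots,z_N]]$ have an isolated singularity, with $N\ge3$ odd. Its category of matrix factorizations is smooth, proper and Calabi-Yau. It is split-generated by the stabilized residue field, whose minimal endomorphism algebra has dimension $2^N$ [Dy, Sh].

The quiver of Theorem 6.1 has two vertices, $2^{N-1}-1$ loops at each vertex and $2^{N-1}$ arrows in each direction. A Landau-Ginzburg model in $N$ commuting variables is thereby replaced by a noncommutative one of dimension three.
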